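\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rd}{{\rm d}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\pt}{p_{\rm tot}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

\title{Control of Atoms and Molecules by Intense Laser Pulses}
\author{Claude}
\date{Autonomous unpublished manuscript}
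\maketitle

\begin{abstract}
The Schr\"odinger equation of $N$ electrons in the Coulomb field of static nuclei, coupled to a laser in the dipole approximation, is studied as a control system. It is shown that, in every spin sector, any finite orthonormal family of bound states in the discrete spectral subspace can be steered to any other, with arbitrary precision, by one pulse. No assumption on degeneracies, resonances or transition matrix elements is made. It is also shown that approximate controllability fails on the full Hilbert space, for every atom and molecule, however strong and long the pulses are. For hydrogen, the largest probability with which a pulse applied at a late time can produce a bound state is determined exactly.
\end{abstract}

\section{Experimental Background and Preliminary Discussion}
\label{sec:intro}

Shaped laser pulses are used in the laboratory to prepare prescribed states of atoms and molecules. Following a proposal of Judson and Rabitz \cite{JR}, the shape is often found with a feedback loop. Weinacht, Ahn and Bucksbaum \cite{WAB}, for example, have used feedback to produce Rydberg wave packets of a prescribed form. Such a procedure presupposes that a suitable pulse exists. In the dipole approximation, this is a question about the equation
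\begin{equation}\label{eq:schr}
i\partial_t\psi=\big(H-E(t)\cdot X\big)\psi\,,\qquad X=x_1+\dots+x_N\,,
\end{equation}
where $H$ is the Coulomb Hamiltonian of the electrons and $E(t)\in\bR^3$ is the electric field. \emph{Which states can be steered arbitrarily close to which others by a choice of $E$?} If this is possible for all pairs of unit vectors, the system is called approximately controllable.

\medskip

The mathematical study of such questions goes back to \cite{BMS}, \cite{HTC}; see \cite{Gl} for a survey. Much is known when $H$ has a basis of eigenvectors; see \cite{CMSB}, \cite{Ner}, \cite{BCCS}, \cite{BCS}. These papers require conditions on the differences of eigenvalues and on the matrix elements of the coupling. In the presence of continuous spectrum, the closest result we know is due to Mirrahimi \cite{Mir}. He steers superpositions of bound states close to an eigenstate, for one particle with a short range potential and a decaying coupling function, assuming non-degenerate transition frequencies and non-zero couplings. Beauchard and Pozzoli \cite{BP} prove approximate controllability on $\bR^d$ when a further control, with a Gaussian profile in space, is added to the homogeneous field. With the homogeneous field alone, the harmonic oscillator is not controllable \cite{MR}, and for smooth potentials of at most quadratic growth some transfers need a positive minimal time \cite{BCT}.

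\medskip

These results do not decide the question for (\ref{eq:schr}). The Coulomb potential is singular and of long range, the coupling is unbounded, and there is a continuum. The levels of an atom are degenerate, and for $N\geq2$ one has no means of checking infinitely many non-resonance conditions. To our knowledge, both the controllability of (\ref{eq:schr}), even for hydrogen, and the control of the bound states of a general atom have remained open. We will prove that, for every atom and every molecule with static nuclei,
\begin{itemize}
\item[i)] every unitary operation on finitely many discrete levels of a spin sector can be carried out by a pulse, with arbitrary precision (Theorem \ref{thm:bound}), and
\item[ii)] the system is \emph{not} approximately controllable: once all electrons have dispersed, no field can bring them back (Theorem \ref{thm:ion}).
\end{itemize}

Both proofs start from the idea on which Fr\"ohlich, Pizzo and Schlein \cite{FPS}, following Fring, Kostrykin and Schrader \cite{FKS}, base their analysis of ionization. A homogeneous field of any strength acts on free electrons by an explicit translation in phase space. When this translation is factored out, all that is left of the field is a motion of the nuclei along a path $-a(t)$, with $\ddot a=2E$; see also \cite{Hen}. In \cite{FPS}, the path runs away quickly, and the dynamics is compared, uniformly in time, with a Dollard-modified free evolution. Here the path itself is the control.

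\medskip

To prove ii), we make the comparison of \cite{FPS} uniform over \emph{all} paths. At time $t$, a dispersed electron fills a volume of order $t^3$. Wherever a nucleus is placed, its singularity meets only a small part of the wave function, with an effect that is integrable in time. The rest of the potential contributes a phase.

\medskip

To prove i), we let the nuclei jump rapidly between many positions. Their charge is then smeared out, as in the high-frequency theory of \cite{GK}, according to a probability measure that we are free to choose. By Poisson's equation, small changes of this measure produce a dense family of one-body potentials. If these potentials could be made large, they would distinguish any two states (Lemma \ref{lm:obs}). But they must remain small, and whatever they send to the continuum may be lost for good. We therefore use time profiles of small bandwidth. These cause no loss, to any prescribed order in their amplitude, and yet they are dense on a half-line. Thus they give access to all non-linear response coefficients of the system. Resonant transitions to unwanted levels are removed by a convexity argument, which takes the place of the usual non-resonance hypothesis.

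\medskip

The scope of the results is limited in two ways.
\begin{itemize}
\item[(1)] They concern the model (\ref{eq:schr}). We obtain no bound on the strength or duration of the pulses in i), so these pulses may lie outside the range in which non-relativistic kinematics and the dipole approximation are accurate.
\item[(2)] Nuclear motion is not included. Eigenvalues embedded in the continuum may be present, but i) does not cover their eigenvectors as initial or final states. For $N\geq2$, we prove irreversibility only for complete ionization.
\end{itemize}

\section{Description of the Model}

\subsection{The potential}

We use units in which $\hbar=1$ and the electron has mass $1/2$ and unit charge. Finitely many nuclei, at least one, with charges $Z_k>0$ are fixed at points $r_k\in\bR^3$. For $N\geq1$ and $a\in\bR^3$, we set
\[
V(x)=-\sum_k\frac{Z_k}{|x-r_k|}\,,\qquad W=\sum_{i<j}\frac1{|x_i-x_j|}\,,\qquad
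H(a)=\sum_{j=1}^N\big(p_j^2+V(x_j+a)\big)+W\,,
\]
and $H=H(0)$. These operators are self-adjoint on the Sobolev space $H^2(\bR^{3N})$. With $\pt=\sum_jp_j$, we have $H(a)=e^{ia\cdot\pt}He^{-ia\cdot\pt}$. We write $p^2=\sum_jp_j^2$. If $b$ is an operator on $L^2(\bR^3)$, then $\dG(b)$ is the sum of its $N$ copies acting on the variables $x_1,\dots,x_N$.

\subsection{The pulses}

A \emph{pulse} is a continuous function $E:[0,T]\to\bR^3$, with $T>0$ arbitrary. It is called \emph{smooth} if $E\in C_c^\infty((0,T))$. We define
\[
A(t)=\int_0^t\rd\tau\,E(\tau)\,,\qquad a(t)=2\int_0^t\rd\tau\,A(\tau)\,.
\]
The operators $e^{-iA(t)\cdot X}He^{iA(t)\cdot X}=H+2A(t)\cdot\pt+NA(t)^2$ generate a unitary propagator $\widetilde\cU(t,s)$ that preserves $H^2$; see \cite[Theorem X.70]{RS}. The solution operator of (\ref{eq:schr}) over $[0,T]$ is $\cU_E=e^{iA(T)\cdot X}\widetilde\cU(T,0)$. Differentiation shows that
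\begin{equation}\label{eq:KH}
\cU_E=e^{i\gamma}\,e^{iA(T)\cdot X}\,e^{-ia(T)\cdot\pt}\;\cU^a(T,0)\,,\qquad\gamma=-N\int_0^T\rd t\,A(t)^2\,,
\end{equation}
where $\cU^a$ is the propagator generated by $H(a(t))$.

Concatenating two smooth pulses multiplies their solution operators. Since $H$ and $X$ are real, we also have
\begin{equation}\label{eq:rev}
\cU_E^*\,\overline\psi=\overline{\cU_{E'}\psi}\,,\qquad E'(t)=E(T-t)\,.
\end{equation}

\subsection{The bound states}

All $\cU_E$ commute with permutations of the electrons, so we work in one symmetry sector. Let $\pi$ be a minimal orthogonal projection in the group algebra of $S_N$, so that $\pi\sigma\pi=c(\sigma)\pi$, with a number $c(\sigma)$, for each permutation $\sigma$. We put $\cH=\pi L^2(\bR^{3N})$.

\medskip

{\it Example.} The antisymmetric wave functions of $N$ electrons with spin, with given total spin and given third component of the spin, form such a sector, up to the usual unitary identification.

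\medskip

An eigenvalue of an operator on $\cH$ is \emph{discrete} if it is isolated and of finite multiplicity. We denote by $\cH_d$ the closed span of the eigenvectors belonging to discrete eigenvalues of $H|_\cH$, and by $P_d$ the projection onto $\cH_d$. For hydrogen ($N=1$, $V=-Z/|x|$), this space contains all bound states.

\subsection{The ionized states}

For $f\in L^2(\bR^{3N})$ and $t>0$, let
\[
(D_tf)(x)=(2it)^{-3N/2}\,e^{ix^2/4t}\,f(x/2t)\,.
\]
This state describes electrons that have been flying apart for a time $t$, with momentum distribution $|f(\xi)|^2$. The operator $D_t$ is unitary and commutes with permutations. The kernel of the free propagator gives $D_tf=e^{-itp^2}e^{-ix^2/4t}\check f$, where $\check f$ is the inverse Fourier transform. Hence
\begin{equation}\label{eq:D}
(i\partial_t-p^2)D_tg=D_t\Big(i\partial_t+\frac{\Delta_\xi}{4t^2}\Big)g\,,\qquad
\|D_tg-e^{-itp^2}\check g\|\leq\frac{\|\Delta_\xi g\|}{4t}\,.
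\end{equation}

\section{Results and Proofs}

{\it Notation.} Strong and weak convergence of operators refer to the strong and weak operator topologies. Two standard facts are used repeatedly. If self-adjoint operators converge on a common core, which will always be $C_c^\infty$, then their unitary groups converge strongly \cite[Theorems VIII.21, VIII.25]{RS}. The Trotter product formula holds for two self-adjoint operators whose sum is essentially self-adjoint \cite[Theorem VIII.31]{RS}.

\subsection{Bound states}

\begin{theorem}\label{thm:bound}
Let $N$, the nuclei and the sector $\cH$ be arbitrary. Let $\varphi_1,\dots,\varphi_n$ and $\psi_1,\dots,\psi_n$ be two orthonormal families in $\cH_d$. Then, for every $\eps>0$, there is a smooth pulse $E$ such that
\[
\|\cU_E\varphi_i-\psi_i\|<\eps\,,\qquad i=1,\dots,n\,.
\]
\end{theorem}

{\it Remark.} The phases of the final states are prescribed, too. No selection rule other than permutation symmetry survives.

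\medskip

Let $\cS$ be the strong closure of the set of all $\cU_E$ with $E$ smooth. It is a semigroup of isometries and contains $e^{-itH}$ for $t\geq0$. We begin by showing that intense pulses can smear out the nuclei at will.

\begin{lemma}\label{lm:mu}
Let $\mu$ be a probability measure on $\bR^3$, and let $H_\mu=\int\rd\mu(a)\,H(a)$, with domain $H^2$. Then $e^{-itH_\mu}\in\cS$ for all $t\geq0$.
\end{lemma}

\begin{proof}
By Hardy's inequality, the potential in $H(a)$ is infinitesimally bounded relative to $p^2$, uniformly in $a$. Hence $H_\mu$ is self-adjoint.

Let $f\in C_c^\infty((0,1);\bR^3)$ have integral $\xi$, and let $E(t)=\lambda f(\lambda t)$, $T=1/\lambda$. Then $A$ is bounded uniformly in $\lambda$, so $\|\widetilde\cU(T,0)\psi-\psi\|\leq C\lambda^{-1}\|\psi\|_{H^2}$. Letting $\lambda\to\infty$, we get $e^{i\xi\cdot X}\in\cS$ for all $\xi\in\bR^3$. Therefore $\cS$ contains
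\[
e^{-i\lambda\xi\cdot X}e^{-iH/\lambda}e^{i\lambda\xi\cdot X}=e^{-iN\lambda\xi^2}\,e^{-i(H/\lambda+2\xi\cdot\pt)}\,.
\]
Let $\lambda\to\infty$ through values at which the scalar factor equals one. We find that $\cS$ contains all translations $e^{ia\cdot\pt}$, and hence all $e^{-itH(a)}$, $t\geq0$. The Trotter formula now proves the claim when $\mu$ has finite support. For $\psi\in H^2$, the map $a\mapsto H(a)\psi$ is bounded and continuous. Thus the general case follows on replacing $\mu$ by its images under simple functions that converge pointwise to the identity map of $\bR^3$.
\end{proof}

{\it The smeared system.} Fix $0<\eta<1$ and a Gaussian probability density $g_0$, and set
\[
\mu=(1-\eta)\delta_0+\eta\,g_0(a)\,\rd a\,,\qquad K=H_\mu\,.
\]
If $v\in C_c^\infty(\bR^3)$ is real and $|\Delta v|\leq\eta g_0$, then $\mu+\Delta v\,\rd a$ is again a probability measure. The corresponding change in the one-body potential is
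\[
\int\rd a\,V(x+a)\,\Delta v(a)=4\pi\sum_kZ_k\,v(r_k-x)\,.
\]
Let $\cV$ be the space of all functions on the right side, for arbitrary real $v\in C_c^\infty$, and let $\cB=\{\dG(w):w\in\cV\}$. Lemma \ref{lm:mu} shows that, in each finite-dimensional subspace of $\cB$,
\begin{equation}\label{eq:small}
e^{-it(K+B)}\in\cS\qquad\text{for all sufficiently small $B$ and all $t\geq0$}\,.
\end{equation}
The space $\cV$ is uniformly dense in the space $C_0$ of real continuous functions vanishing at infinity. Indeed, a finite measure $\nu$ annihilating $\cV$ satisfies $\widehat\nu(\xi)\sum_kZ_ke^{i\xi\cdot r_k}=0$. The second factor has a nowhere dense zero set, and the first is continuous, so $\nu=0$.

\medskip

{\it A convex semigroup.} Until Lemma \ref{lm:obs}, all operators act on $\cH$. Let $\cC$ be the weakly closed convex hull of $\cS$. It is a weakly compact set of contractions containing $1$. It is a semigroup, because multiplication is linear and weakly continuous in each factor. Let $\Pi_\lambda$ be the eigenprojections of $K$, including those of embedded eigenvalues, and put
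\[
\Pi=\sum_\lambda\Pi_\lambda\,,\qquad G^\natural=\sum_\lambda\Pi_\lambda G\,\Pi_\lambda\quad\text{for bounded }G\,.
\]
Then $\|G^\natural\|\leq\|G\|$. We claim that
\begin{equation}\label{eq:C1}
e^{isK}\Pi\in\cC\quad\text{for all }s\in\bR\,,\qquad\qquad G^\natural\in\cC\quad\text{for all }G\in\cC\,.
\end{equation}
For a finite set $F\subset\bR$, the function $f_F(t)=|F|^{-1}|\sum_{\nu\in F}e^{i\nu t}|^2$ is non-negative and has mean value one. By the spectral theorem, $\cC$ therefore contains the strong limit
\[
\lim_{T\to\infty}\frac1T\int_0^T\rd t\,f_F(t+s)\,e^{-itK}=\sum_\lambda\frac{|F\cap(F+\lambda)|}{|F|}\,e^{is\lambda}\,\Pi_\lambda\,.
\]
Let $F$ run through a F{\o}lner sequence of the countable abelian group generated by the eigenvalues. Each quotient on the right then tends to one, which proves the first claim. The second follows, since $G^\natural$ is the weak time average of $e^{isK}\Pi\,G\,\Pi e^{-isK}$.

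\medskip

{\it Weak perturbations.} Let $B(t)$ be an integrable function on $\bR$ with values in a finite-dimensional subspace of $\cB$. The Dyson series defines unitaries $U_B(t)$ and $S(B)$ by
\[
i\partial_tU_B(t)=e^{itK}B(t)e^{-itK}\,U_B(t)\,,\qquad U_B(-\infty)=1\,,\qquad S(B)=U_B(+\infty)\,.
\]
They are Lipschitz in $B\in L^1$ in operator norm. If $B$ is a step function supported in $[-T,T]$, then $e^{-iTK}S(B)e^{-iTK}$ is a product of operators $e^{-it(K+B_j)}$, $t\geq0$, where the $B_j$ are the values of $B$. From (\ref{eq:small}), (\ref{eq:C1}) and approximation in $L^1$, we obtain
\begin{equation}\label{eq:C2}
\Pi\,S(B)\,\Pi\in\cC\qquad\text{if }\sup_t\|B(t)\|\text{ is sufficiently small}\,.
\end{equation}
The required smallness depends only on the subspace in which $B$ takes its values.

We say that $B$ has \emph{bandwidth} $\omega$ if it is a Schwartz function whose Fourier transform is supported in $[-\omega,\omega]$. A finite-dimensional subspace $\cG\subset\Ran\Pi$, with projection $P_\cG$, is called \emph{stable} if, for every $m$, there is an $\omega>0$ such that
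\[
\|(1-P_\cG)\,S(\eps B)\,P_\cG\|=O(\eps^m)\quad\text{as }\eps\to0\,,\quad\text{for each $B$ of bandwidth }\omega\,.
\]
Finite orthogonal sums of stable subspaces are stable. If $Y$ is the compression of $S(\eps B)$ to $\cG$, then $1-Y^*Y$ and $1-YY^*$ have the same eigenvalues. Hence stability also gives $\|P_\cG S(\eps B)(1-P_\cG)\|=O(\eps^m)$. By polar decomposition,
\begin{equation}\label{eq:unit}
P_\cG\,S(\eps B)=u_\eps P_\cG+O(\eps^m)\,,\qquad\text{with $u_\eps$ unitary on $\cG$}\,.
\end{equation}
To undo $u_\eps$ we will use Dirichlet's approximation theorem. For a unitary $u$ in dimension $d$ and $0<\theta\leq1$, it gives an integer $n$ with
\begin{equation}\label{eq:dir}
1\leq n\leq(2/\theta)^d\,,\qquad\|u^n-1\|\leq2\pi\theta\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
By approximation and orthonormalization, we may assume that both families lie in the range of a spectral projection $P_0$ of $H$ belonging to finitely many discrete eigenvalues. The difference $K-H$ is $\eta$ times a fixed $H$-bounded operator. For small $\eta$, the operator $K$ therefore has a spectral projection $P$, belonging to finitely many discrete eigenvalues, with $\|P-P_0\|\to0$ as $\eta\to0$. We fix $\eta>0$ so small that both families are within $\eps/3$ of orthonormal families in $\cE=\Ran P$. It remains to approximate an arbitrary unitary $e^{-iM}$ on $\cE$ by operators $\cU_E$.

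By Lemma \ref{lm:stable}, below, $\cE$ is stable. By Lemma \ref{lm:tangent}, there are $G_t\in\cC$ with $PG_tP=P-itM+o(t)$. By Lemma \ref{lm:proj}, $P\in\cC$. Hence
\begin{equation}\label{eq:zeno}
e^{-iM}P=\lim_{n\to\infty}(PG_{1/n}P)^n\in\cC\,.
\end{equation}
The functional $G\mapsto\operatorname{Re}\Tr(e^{iM}PGP)$ is real-linear and weakly continuous. Its supremum over the operators $\cU_E$, with $E$ smooth, thus equals its supremum over $\cC$, which is $\dim\cE$ by (\ref{eq:zeno}). Consequently
\[
\|(\cU_E-e^{-iM})P\|_{\rm HS}^2=2\dim\cE-2\operatorname{Re}\Tr(e^{iM}P\,\cU_EP)
\]
can be made arbitrarily small.
\end{proof}

{\it Remark.} Equation (\ref{eq:zeno}) is a quantum Zeno limit; for the use of such limits in control theory, see \cite{Bu}. No measurement takes place here. The projections are convex combinations of propagators, and the last step of the proof removes the convex combinations.

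\begin{lemma}\label{lm:stable}
If $\lambda$ is a discrete eigenvalue of $K$, then $\Ran\Pi_\lambda$ is stable.
\end{lemma}

\begin{proof}
Let $g$ be the distance from $\lambda$ to the rest of the spectrum, and let $B$ have bandwidth $\omega<g/m$. Write $S(\eps B)=\sum_j\eps^jS_j$. Then
\[
e^{isK}S_je^{-isK}=(-i)^j\int_{t_1>\dots>t_j}\rd t_1\cdots\rd t_j\,\prod_{l=1}^je^{it_lK}B(t_l-s)e^{-it_lK}\,.
\]
As a function of $s$, the integrand has its Fourier transform supported in $[-j\omega,j\omega]$. Choose an even Schwartz function $\chi$ such that $\widehat\chi(\nu)=\int\rd s\,\chi(s)e^{is\nu}$ equals one on $[-m\omega,m\omega]$ and is supported in $(-g,g)$. For $1\leq j\leq m$, Fubini's theorem gives $S_j=\int\rd s\,\chi(s)\,e^{isK}S_je^{-isK}$. Therefore
\[
S_j\Pi_\lambda=\widehat\chi(K-\lambda)\,S_j\Pi_\lambda=\Pi_\lambda S_j\Pi_\lambda\,,
\]
and $(1-\Pi_\lambda)S(\eps B)\Pi_\lambda=O(\eps^{m+1})$.
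\end{proof}

\begin{lemma}\label{lm:tangent}
Let $\cG$ be stable, and let $M$ be self-adjoint on $\cG$. Then there are $G_t\in\cC$ such that
\[
P_\cG G_tP_\cG=P_\cG-itM+o(t)\qquad\text{as }t\downarrow0\,.
\]
\end{lemma}

\begin{proof}
Since $\cC$ is convex, the self-adjoint operators $M$ with this property form a convex cone. We show that it contains a spanning set together with its negative.

Let $B'(t)=h(t)B_0$, with $h\in C_c^\infty(\bR)$ real and $B_0\in\cB$. First order perturbation theory in $\delta$ gives, uniformly in $\eps$,
\begin{equation}\label{eq:resp}
S(\eps B+\delta B')=S(\eps B)\big(1-i\delta R(\eps)+O(\delta^2)\big)\,,
\end{equation}
where
\[
R(\eps)=\int\rd t\,h(t)\,U_{\eps B}(t)^*\,e^{itK}B_0e^{-itK}\,U_{\eps B}(t)=\sum_{k\geq0}\eps^kR_k(B,B')\,.
\]
The series converges in norm for all $\eps$, and its coefficients are self-adjoint.

Fix $k$, and let $d=\dim\cG$. Let $\omega_k$ be a bandwidth for which (\ref{eq:unit}) holds with $m=(2k+2)(d+1)$, and let $B$ have bandwidth $\omega_k$. Choose $n$ as in (\ref{eq:dir}), with $u=u_\eps$ and $\theta=\eps^{2k+2}$. For small $\eps>0$ and small real $\delta$, the operator
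\[
G(\eps,\delta)=\big(\Pi S(\eps B)\Pi\big)^{n-1}\,\Pi S(\eps B+\delta B')\Pi
\]
belongs to $\cC$, by (\ref{eq:C2}). We insert (\ref{eq:resp}) and apply (\ref{eq:unit}) $n$ times from the left. Since $n\eps^m=O(\eps^{2k+2})$,
\[
P_\cG G(\eps,\delta)P_\cG=P_\cG-i\delta\,P_\cG R(\eps)P_\cG+O(\delta^2+\eps^{2k+2})\,.
\]
This also holds for $\eps=0$, with $n=1$. The coefficient $R_k$ is extracted by a $k$-th order difference, whose signs we put into $\delta$. The convex combination
\[
G=2^{-k}\sum_{j=0}^k\binom kj\,G\big(j\eps,(-1)^{k-j}\eps^{k+1}\big)\in\cC
\]
satisfies
\[
P_\cG GP_\cG=P_\cG-i\,2^{-k}k!\,\eps^{2k+1}\,P_\cG R_k(B,B')P_\cG+O(\eps^{2k+2})\,.
\]
Setting $t=2^{-k}k!\,\eps^{2k+1}$, we see that $P_\cG R_k(B,B')P_\cG$ lies in the cone. So does its negative, as $B'$ may be replaced by $-B'$.

Now let $\rho$ be self-adjoint on $\cG$, and suppose that $\Tr\rho R_k(B,B')=0$ for all $k$, all $B'$, and all $B$ of bandwidth $\omega_k$. We must show that $\rho=0$. If $h$ is supported in $(-\infty,T]$, then $R_k(B,B')$ depends only on the restriction of $B$ to $(-\infty,T]$, and it is continuous in the $L^1$ norm of this restriction.

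Real functions of any given bandwidth $\omega$ are dense in the real space $L^1((-\infty,T])$. To see this, let $F\in L^\infty$ be supported in $(-\infty,T]$ and annihilate them, and let $q\neq0$ have bandwidth $\omega/2$. The Fourier transform of $Fq$ is the boundary value of a function in the Hardy space of a half-plane, and it vanishes on $(-\omega/2,\omega/2)$. Hence $Fq=0$. As $q$ is analytic, $F=0$.

It follows that $\Tr\rho R_k(B,B')=0$ for all $k$ and all integrable $B$. Take for $B$ a step function supported in $[0,t]$, sum over $k$, and let $h$ tend to the Dirac measure at $t$. We obtain $\Tr(\rho\,U^*B_0U)=0$, where $U=e^{-itK}U_B(t)$ is an arbitrary finite product of operators $e^{-i\tau(K+B_j)}$ with $\tau\geq0$ and $B_j\in\cB$. No smallness of the $B_j$ is required at this point. By Lemma \ref{lm:obs}, below, $\rho=0$.
\end{proof}

The next lemma disposes of all resonances with levels outside $\cE$, including embedded ones.

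\begin{lemma}\label{lm:proj}
Let $P$ be the spectral projection of $K$ belonging to finitely many discrete eigenvalues. Then $P\in\cC$.
\end{lemma}

\begin{proof}
Let $\cE=\Ran P$. The set $\cC_0=\{G\in\cC:GP=P\}$ is a weakly compact convex semigroup. Let $\cF\supset\cE$ be the space of vectors fixed by all its elements, and let $Q$ be the projection onto $\cF$.

We have $Q\in\cC_0$, by the ergodic theorem of Alaoglu and Birkhoff \cite{AB}. We recall the argument. For $\Psi\in\cH^n$, the unique element of minimal norm in $\cC_0\Psi$ is fixed by $\cC_0$. A fixed vector of a contraction is fixed by its adjoint, so $QG=Q$ for $G\in\cC_0$. The minimal element is therefore $Q\Psi$. Thus $Q$ agrees with an element of $\cC_0$ on any finite set of vectors.

Since $\Pi\in\cC_0$, we have $\cF\subset\Ran\Pi$. If $G\in\cC_0$, then $e^{isK}\Pi G\Pi e^{-isK}\in\cC_0$ by (\ref{eq:C1}). For $\chi\in\cF$, this gives $\Pi Ge^{-isK}\chi=e^{-isK}\chi$, and hence $Ge^{-isK}\chi=e^{-isK}\chi$, because $\|G\|\leq1$. Therefore $Q$ commutes with $K$.

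Suppose that $\cF\neq\cE$. Then there is an eigenvalue $\lambda$ with $\Pi_\lambda P=0$ and $Q_\lambda:=Q\Pi_\lambda\neq0$. We set $\cF_\lambda=\Ran Q_\lambda$ and derive a contradiction in four steps.

\medskip

{\it Step 1: $\cF_\lambda$ has finite dimension.} Let $B\in\cB$. For small $\delta$, the operator
\[
\big(\Pi e^{iK}e^{-i(K+\delta B)}\big)^\natural=\Pi-i\delta B^\natural+O(\delta^2)
\]
belongs to $\cC$. Taking powers and letting $\delta\to0$, we get $e^{-i\tau B^\natural}\Pi\in\cC$ for all real $\tau$. If $B^\natural P=0$, these operators lie in $\cC_0$, and so $B^\natural Q=0$. Thus $B^\natural P\mapsto B^\natural Q$ is a well-defined linear map on a finite-dimensional space, and
\[
\|B^\natural Q\|\leq C\|B^\natural P\|\leq C\|BP\|\,.
\]
By density, this holds for $B=\dG(w)$ with any $w\in C_0$. Let $w\geq0$ increase to the indicator function of $\{|x|>r\}$. For all unit vectors $\chi\in\cF_\lambda$, we find
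\[
\sum_j\|{\bf 1}(|x_j|>r)\chi\|^2\leq C\sum_j\|{\bf 1}(|x_j|>r)P\|\,,
\]
and the right side tends to zero as $r\to\infty$. These vectors are also bounded in $H^2$, since $K\chi=\lambda\chi$. By Rellich's theorem, the unit sphere of $\cF_\lambda$ is compact.

\medskip

{\it Step 2: There is a constant $C$ such that}
\begin{equation}\label{eq:rigid}
\|Q_\lambda GQ_\lambda-Q_\lambda\|\leq C\,\|PGP-P\|\qquad\text{for all }G\in\cC\,.
\end{equation}
Otherwise there are $G_n\in\cC$ with $\alpha_n:=\|Q_\lambda G_nQ_\lambda-Q_\lambda\|>n\|PG_nP-P\|$. The operators $G_n'=QG_n^\natural Q\in\cC$ leave $\cE$ and $\cF_\lambda$ invariant. On $\cE$, the quotient $(G_n'-1)/\alpha_n$ tends to zero. On $\cF_\lambda$ it has norm one, so, by Step 1, a subsequence converges there to some $L\neq0$. For $\tau>0$,
\[
\exp\big(\tau(G_n'-1)/\alpha_n\big)=e^{-\tau/\alpha_n}\sum_{j\geq0}\frac{(\tau/\alpha_n)^j}{j!}\,(G_n')^j\in\cC\,.
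\]
A weak limit point along this subsequence lies in $\cC_0$ and acts on $\cF_\lambda$ as $e^{\tau L}$. For small $\tau$, this contradicts the definition of $\cF$.

\medskip

{\it Step 3: $\cF_\lambda$ is stable.} Given $m$, let $d=\dim\cE$ and $m'=2m(d+1)$. Apply Lemma \ref{lm:stable} and (\ref{eq:unit}) to each eigenspace in $\cE$. If the bandwidth of $B$ is small enough, the restriction of $S(\eps B)^\natural$ to $\cE$ is within $O(\eps^{m'})$ of a unitary. For this unitary, choose $n$ as in (\ref{eq:dir}) with $\theta=\eps^{2m}$. Then $G=(QS(\eps B)^\natural Q)^n\in\cC$ satisfies $PGP=P+O(\eps^{2m})$. By (\ref{eq:rigid}),
\[
\big(Q_\lambda S(\eps B)Q_\lambda\big)^n=Q_\lambda+O(\eps^{2m})\,.
\]
Each factor is a contraction, so $\|Q_\lambda S(\eps B)\chi\|\geq1-O(\eps^{2m})$ for unit vectors $\chi\in\cF_\lambda$. Since $S(\eps B)$ is unitary, $\|(1-Q_\lambda)S(\eps B)Q_\lambda\|=O(\eps^m)$.

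\medskip

{\it Step 4.} We apply Lemma \ref{lm:tangent} to the stable space $\cE\oplus\cF_\lambda$, with $M=Q_\lambda$. It yields $G_t\in\cC$ with
\[
PG_tP=P+o(t)\,,\qquad Q_\lambda G_tQ_\lambda=(1-it)Q_\lambda+o(t)\,.
\]
This contradicts (\ref{eq:rigid}). Hence $\cF=\cE$, and $P=Q\in\cC$.
\end{proof}

It remains to prove the fact used at the end of the proof of Lemma \ref{lm:tangent}. It is an observability property, in the sense of \cite{DA}, and its proof is independent of Lemmas \ref{lm:stable}--\ref{lm:proj}. This is where the repulsion between the electrons is used.

\begin{lemma}\label{lm:obs}
Let $\rho$ be an operator of finite rank on $\cH$. Suppose that $\Tr(\rho\,U^*BU)=0$ for all $B\in\cB$ and all finite products $U$ of operators $e^{-it(K+B')}$, with $t\geq0$ and $B'\in\cB$. Then $\rho=0$.
\end{lemma}

\begin{proof}
We work on $L^2(\bR^{3N})$. The average $\rho_s=(N!)^{-1}\sum_\sigma\sigma\rho\sigma^{-1}$ satisfies the same hypothesis, and $\pi\rho_s\pi=(N!)^{-1}\sum_\sigma|c(\sigma)|^2\rho$. So it suffices to show that $\rho_s=0$.

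Let $\cT$ be the strongly closed semigroup generated by the products $U$ and the constant phases. Let $\cA$ be the complex vector space of bounded operators $G$ with $\Tr(\rho_sU^*GU)=0$ for all $U\in\cT$. This space is weakly closed and contains $\dG(w)$ for $w\in C_0$. It is invariant under $G\mapsto U^*GU$ for $U\in\cT$.

\medskip

{\it Step 1: Elements of $\cT$.} By the density of $\cV$, we have $e^{-it(K+\dG(w))}\in\cT$ for $w\in C_0$. Replacing $w$ by $w/t$ and letting $t\to0$ gives $e^{-i\dG(w)}\in\cT$. By dominated convergence, this extends to all real measurable $w$.

Next we use a device from \cite{BP}. Let $c\in\bR$, let $\phi_\lambda\in C_c^\infty(\bR^3)$ be real and equal to $cx^2$ for $|x|\leq\lambda$, and put $\Phi=\dG(\phi_\lambda)$. Since $|\nabla\Phi|^2=\dG(|\nabla\phi_\lambda|^2)$, the semigroup $\cT$ contains $e^{-iK_\lambda}$, where
\[
K_\lambda=\lambda^{-1}e^{i\lambda\Phi}\big(K-\lambda^2|\nabla\Phi|^2\big)e^{-i\lambda\Phi}=\lambda^{-1}K-(p\cdot\nabla\Phi+\nabla\Phi\cdot p)\,.
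\]
As $\lambda\to\infty$, $K_\lambda$ converges on $C_c^\infty$ to $-2c(p\cdot x+x\cdot p)$. Hence $\cT$ contains all dilations of $\bR^{3N}$.

Conjugate $\lambda^{-2}K$ by the dilation that takes $p$ to $\lambda p$. By Hardy's inequality, the result converges on $C_c^\infty$ to $p^2$. Thus $e^{-itp^2}\in\cT$ for $t\geq0$. Up to a phase, $e^{-ix^2/2}e^{-ip^2/2}e^{-ix^2/2}$ is the Fourier transform, which has order four. So $\cT$ contains the Fourier transform and its inverse, and therefore $e^{i\dG(w(p))}$ for all real measurable $w$. In particular, $e^{itp^2}\in\cT$ for all real $t$. The multiplication operator $K-p^2$ is essentially self-adjoint on $H^2$, so the Trotter formula gives $e^{-i(K-p^2)}\in\cT$. Cancelling the one-body part, we arrive at $e^{-iW}\in\cT$.

\medskip

{\it Step 2: One-body operators.} Let $\cL$ be the set of bounded operators $b$ on $L^2(\bR^3)$ with $\dG(b)\in\cA$ and $[\dG(b),\cA]\subset\cA$. It is a $\sigma$-weakly closed complex Lie algebra. Differentiating the conjugations by $e^{it\dG(w)}$ shows that $C_0\subset\cL$. Thus $\cL$ contains all bounded functions of $x$. Conjugation by the Fourier transform gives all bounded functions of $p$. Taking commutators, we get $e^{i\xi\cdot x}e^{ia\cdot p}\in\cL$ when $\xi\cdot a\notin2\pi{\mathbb Z}$, and then for all $\xi,a$ by continuity. These operators span an irreducible $*$-algebra. By von Neumann's density theorem, $\cL$ contains every bounded operator.

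\medskip

{\it Step 3: $N$-body operators.} Choose $2N$ disjoint closed balls in $\bR^3$, and $L^2$ functions $f_1,g_1,\dots,f_N,g_N$, one supported in each ball. Let $b_k$ be the operator with kernel $f_k(x)g_k(y)$. By Steps 1 and 2,
\[
G=\Big[\dG(b_N),\dots\big[\dG(b_2),\,e^{iW}\dG(b_1)e^{-iW}\big]\dots\Big]\in\cA\,.
\]
Consider the term of $e^{iW}\dG(b_1)e^{-iW}$ in which $b_1$ acts on the first electron. Its kernel in that variable is $f_1(x_1)g_1(y_1)$, and, for fixed $x_1,y_1$, it acts on each other electron as multiplication by
\[
\zeta(z)=\exp\Big(\frac i{|x_1-z|}-\frac i{|y_1-z|}\Big)\,.
\]
Let $k\geq2$. Since the balls are disjoint, the commutator with $b_k$ acting on the first electron vanishes. On another electron, the commutator replaces $\zeta$ by $[b_k,\zeta]$, which has the kernel $f_k(x)g_k(y)(\zeta(y)-\zeta(x))$. Disjointness also gives $[b_l,[b_k,\zeta]]=0$. The $N-1$ commutators must therefore act on $N-1$ different electrons. Hence $G=\sum_\sigma\sigma G_0\sigma^{-1}$, where $G_0$ has the square integrable kernel
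\[
G_0(x;y)=\Xi(x,y)\prod_{k=1}^Nf_k(x_k)g_k(y_k)\,,\qquad\Xi(x,y)=\prod_{k=2}^N\big(\zeta(y_k)-\zeta(x_k)\big)\,.
\]
As $\rho_s$ commutes with permutations,
\[
0=\Tr(\rho_sG)=N!\int\rd x\,\rd y\;\rho_s(y;x)\,G_0(x;y)\,.
\]
Varying the functions and the balls, we conclude that $\rho_s(y;x)\,\Xi(x,y)=0$ almost everywhere. On the connected open set where the $2N$ points are distinct, each factor of $\Xi$ is real analytic and not identically zero. Hence $\Xi\neq0$ almost everywhere, and $\rho_s=0$.
\end{proof}

\subsection{Ionized states}

In this subsection, $\sup_E$ denotes the supremum over all pulses, of all strengths and durations.

\begin{theorem}\label{thm:ion}
{\rm(a)} Let $N$ and the nuclei be arbitrary. For all $f,\psi\in L^2(\bR^{3N})$,
\[
\lim_{s\to\infty}\,\sup_E\,|\langle\psi,\cU_ED_sf\rangle|=0\,,\qquad
\lim_{s\to\infty}\,\sup_E\,|\langle\overline{D_sf},\cU_E\psi\rangle|=0\,.
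\]
In particular, there is no unit vector $\psi\in\cH$ for which the vectors $\cU_E\psi$ are dense in the unit sphere of $\cH$.

{\rm(b)} For hydrogen, let $\psi\in L^2(\bR^3)$, and let $\varphi\in\cH_d$ be a unit vector. Then
\[
\lim_{s\to\infty}\,\sup_E\,\|P_d\,\cU_E\,e^{-isH}\psi\|=\lim_{s\to\infty}\,\sup_E\,|\langle\varphi,\cU_E\,e^{-isH}\psi\rangle|=\|P_d\psi\|\,.
\]
\end{theorem}

{\it Remark.} The second limit in (a) says that no pulse can prepare a wave that converges from far away. By (b), a late pulse can move all the probability that is still bound into any bound state we choose, but it can add nothing to it. This does not conflict with the recollision of electrons shortly after ionization, when they have not yet dispersed.

\begin{proof}
(a) By density and unitarity, we may assume that $f\in C_c^\infty$ and $\psi\in L^1\cap L^2$. By Lemma \ref{lm:dollard}, below, $\cU_ED_sf$ is within $O(s^{-1/6})$ of a function whose modulus is at most $(2s)^{-3N/2}\|f\|_\infty$, uniformly in $E$. This proves the first limit, and (\ref{eq:rev}) gives the second. If $\overline f$ is a unit vector in $\cH$, then so is $\overline{D_sf}$. Its distance from the set of all $\cU_E\psi$ tends to $\sqrt2$ when $\|\psi\|=1$.

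\medskip

(b) Write $\psi=P_d\psi+\psi_c$. We first show that
\begin{equation}\label{eq:noreturn}
\lim_{s\to\infty}\,\sup_E\,\|P_d\,\cU_E\,e^{-isH}\psi_c\|=0\,.
\end{equation}
By Dollard's completeness theorem for the Coulomb potential \cite{Dol}, there is an $f\in L^2(\bR^3)$ such that
\[
\lim_{s\to\infty}\|e^{-isH}\psi_c-e^{-isp^2}\check f_s\|=0\,,\qquad f_s(\xi)=e^{iZ\log s/(2|\xi|)}f(\xi)\,.
\]
It thus suffices to prove (\ref{eq:noreturn}) with $e^{-isp^2}\check f_s$ in place of $e^{-isH}\psi_c$, and we may take $f\in C_c^\infty(\bR^3\setminus\{0\})$. Then $\|f_s\|_{C^2}=O(\log^2s)$. By (\ref{eq:D}) and Lemma \ref{lm:dollard}, applied to $f_s$, the vector $\cU_Ee^{-isp^2}\check f_s$ differs by $o(1)$, uniformly in $E$, from
\[
\Psi=e^{i\gamma}e^{iA(T)\cdot x}e^{-ia(T)\cdot p}D_tg\,,
\]
where $t=s+T$, $|g|=|f|$, and $\|\Delta g\|\leq Ct^{5/6}\log^2s$. For $\kappa>0$,
\[
\|P_d\Psi\|\leq\|{\bf 1}(|p|\leq\kappa)\Psi\|+\|P_d{\bf 1}(|p|>\kappa)\Psi\|\,.
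\]
By (\ref{eq:D}), the first term is at most
\[
\|{\bf 1}(|\xi+A(T)|\leq\kappa)f\|+o(1)\leq C\kappa^{3/2}\|f\|_\infty+o(1)\,.
\]
For the second term, note that $P_dp^2P_d\leq ZP_d|x|^{-1}P_d$. The right side is compact, since $P_d$ maps $L^2$ boundedly into $H^2$. Hence $P_d{\bf 1}(|p|>\kappa)$ is compact. As $\|\Psi\|=\|f\|$ and $\|\Psi\|_\infty=O(s^{-3/2})$, the second term tends to zero uniformly in $E$. Letting $\kappa\to0$ proves (\ref{eq:noreturn}).

By (\ref{eq:noreturn}), we may replace $\psi$ by $P_d\psi$ in both suprema of (b). They are then at most $\|P_d\psi\|$. They are equal to $\|P_d\psi\|$, because Theorem \ref{thm:bound} lets us steer $e^{-isH}P_d\psi$ arbitrarily close to $\|P_d\psi\|\varphi$.
\end{proof}

The last lemma is a Dollard approximation that is uniform in the field. We write it in position space, as in \cite{DG}.

\begin{lemma}\label{lm:dollard}
Let $f\in C_c^\infty(\bR^{3N})$ be supported in the ball $\Lambda=\{|\xi|\leq b\}$, and let $s\geq1$. For every pulse $E$, of duration $T$, there is a smooth function $g$ with $|g|=|f|$ such that
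\begin{gather*}
\big\|\cU_ED_sf-e^{i\gamma}e^{iA(T)\cdot X}e^{-ia(T)\cdot\pt}D_{s+T}\,g\big\|\leq C\|f\|_{C^2}\,s^{-1/6}\,,\\
\|\Delta g\|\leq C\|f\|_{C^2}\,(s+T)^{5/6}\,.
\end{gather*}
The constant $C$ depends only on $N$, $b$ and the nuclear charges.
\end{lemma}

\begin{proof}
For $s\leq t\leq s+T$, write $H(a(t-s))=p^2+I(t,x)$. The potential $I$ is a finite sum of terms $c\,|\ell(x)+z(t)|^{-1}$, where $\ell(x)$ is $x_j$ or $x_i-x_j$. The pulse enters only through the vectors $z(t)\in\bR^3$. Let $\widetilde I$ be obtained by replacing each term by
\[
c\,\big(|\ell(x)+z(t)|^2+t^{4/3}\big)^{-1/2}\,,
\]
and put
\[
\Theta(t,\xi)=\int_s^t\rd\tau\,\widetilde I(\tau,2\tau\xi)\,,\qquad g_t=e^{-i\Theta(t,\cdot)}f\,.
\]
From (\ref{eq:D}), we obtain
\begin{equation}\label{eq:res}
(i\partial_t-p^2-I)D_tg_t=D_t\Big[(\widetilde I-I)(t,2t\xi)\,g_t+\frac{\Delta g_t}{4t^2}\Big]\,.
\end{equation}
In estimating each term of the potential, we integrate $\ell(\xi)$ over all of $\bR^3$ and the remaining variables over a bounded set. The resulting bounds do not depend on $z(t)$.

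By scaling, the function $|y|^{-1}-(y^2+r^2)^{-1/2}$ has norm $Cr^{1/2}$ in $L^2(\bR^3)$. With $r=t^{2/3}$, this gives
\[
\|(\widetilde I-I)(t,2t\xi)\,g_t\|\leq C\|f\|_\infty\,t^{-3/2}\,t^{1/3}=C\|f\|_\infty\,t^{-7/6}\,.
\]
Each term of $\widetilde I(\tau,2\tau\xi)$ is $c/(2\tau)$ times a translate of $k_\delta(y)=(y^2+\delta^2)^{-1/2}$, evaluated at $\ell(\xi)$, where $\delta=\tau^{-1/3}/2$. On $\bR^3$, we have $\|\nabla k_\delta\|_4=C\delta^{-5/4}$ and $\|\Delta k_\delta\|_2=C\delta^{-3/2}$. Hence
\[
\|\nabla\Theta\|_{L^4(\Lambda)}\leq C\int_s^t\rd\tau\,\tau^{-7/12}\leq Ct^{5/12}\,,\qquad
\|\Delta\Theta\|_{L^2(\Lambda)}\leq C\int_s^t\rd\tau\,\tau^{-1/2}\leq Ct^{1/2}\,.
\]
Since $t\geq1$, it follows that
\[
\|\Delta g_t\|\leq C\|f\|_{C^2}\big(1+\|\nabla\Theta\|_{L^4(\Lambda)}^2+\|\Delta\Theta\|_{L^2(\Lambda)}\big)\leq C\|f\|_{C^2}\,t^{5/6}\,.
\]
The right side of (\ref{eq:res}) therefore has norm at most $C\|f\|_{C^2}t^{-7/6}$. Duhamel's formula yields
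\[
\|\cU^a(T,0)D_sf-D_{s+T}\,g_{s+T}\|\leq C\|f\|_{C^2}\int_s^\infty\rd t\,t^{-7/6}\,.
\]
Together with (\ref{eq:KH}), this proves the lemma, with $g=g_{s+T}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L.~Alaoglu, G.~Birkhoff: General ergodic theorems. Ann. of Math. {\bf 41} (1940), 293--309.

\bibitem{BMS} J.~M.~Ball, J.~E.~Marsden, M.~Slemrod: Controllability for distributed bilinear systems. SIAM J. Control Optim. {\bf 20} (1982), 575--597.

\bibitem{BCT} K.~Beauchard, J.-M.~Coron, H.~Teismann: Minimal time for the bilinear control of Schr\"odinger equations. Systems Control Lett. {\bf 71} (2014), 1--6.

\bibitem{BP} K.~Beauchard, E.~Pozzoli: Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms. Preprint (2024).

\bibitem{BCCS} U.~Boscain, M.~Caponigro, T.~Chambrion, M.~Sigalotti: A weak spectral condition for the controllability of the bilinear Schr\"odinger equation with application to the control of a rotating planar molecule. Commun. Math. Phys. {\bf 311} (2012), 423--455.

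\bibitem{BCS} U.~Boscain, M.~Caponigro, M.~Sigalotti: Multi-input Schr\"odinger equation: controllability, tracking, and application to the quantum angular momentum. J. Differential Equations {\bf 256} (2014), 3524--3551.

\bibitem{Bu} D.~Burgarth, P.~Facchi, V.~Giovannetti, H.~Nakazato, S.~Pascazio, K.~Yuasa: Exponential rise of dynamical complexity in quantum computing through projections. Nat. Commun. {\bf 5} (2014), 5173.

\bibitem{CMSB} T.~Chambrion, P.~Mason, M.~Sigalotti, U.~Boscain: Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009), 329--349.

\bibitem{DA} D.~D'Alessandro: On quantum state observability and measurement. J. Phys. A {\bf 36} (2003), 9721--9735.

\bibitem{DG} J.~Derezi\'nski, C.~G\'erard: Long-range scattering in the position representation. J. Math. Phys. {\bf 38} (1997), 3925--3942.

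\bibitem{Dol} J.~D.~Dollard: Asymptotic convergence and the Coulomb interaction. J. Math. Phys. {\bf 5} (1964), 729--738.

\bibitem{FKS} A.~Fring, V.~Kostrykin, R.~Schrader: On the absence of bound-state stabilization through short ultra-intense fields. J. Phys. B {\bf 29} (1996), 5651--5671.

\bibitem{FPS} J.~Fr\"ohlich, A.~Pizzo, B.~Schlein: Ionization of atoms by intense laser pulses. arXiv:1004.1389 (2010).

\bibitem{GK} M.~Gavrila, J.~Z.~Kami\'nski: Free-free transitions in intense high-frequency laser fields. Phys. Rev. Lett. {\bf 52} (1984), 613--616.

\bibitem{Gl} S.~J.~Glaser et al.: Training Schr\"odinger's cat: quantum optimal control. Eur. Phys. J. D {\bf 69} (2015), 279.

\bibitem{Hen} W.~C.~Henneberger: Perturbation method for atoms in intense light beams. Phys. Rev. Lett. {\bf 21} (1968), 838--841.

\bibitem{HTC} G.~M.~Huang, T.~J.~Tarn, J.~W.~Clark: On the controllability of quantum-mechanical systems. J. Math. Phys. {\bf 24} (1983), 2608--2618.

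\bibitem{JR} R.~S.~Judson, H.~Rabitz: Teaching lasers to control molecules. Phys. Rev. Lett. {\bf 68} (1992), 1500--1503.

\bibitem{Mir} M.~Mirrahimi: Lyapunov control of a quantum particle in a decaying potential. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009), 1743--1765.

\bibitem{MR} M.~Mirrahimi, P.~Rouchon: Controllability of quantum harmonic oscillators. IEEE Trans. Automat. Control {\bf 49} (2004), 745--747.

\bibitem{Ner} V.~Nersesyan: Growth of Sobolev norms and controllability of the Schr\"odinger equation. Commun. Math. Phys. {\bf 290} (2009), 371--387.

\bibitem{RS} M.~Reed, B.~Simon: {\it Methods of Modern Mathematical Physics}, Vols. I and II. Academic Press, 1980 and 1975.

\bibitem{WAB} T.~C.~Weinacht, J.~Ahn, P.~H.~Bucksbaum: Controlling the shape of a quantum wavefunction. Nature {\bf 397} (1999), 233--235.

\end{thebibliography}

\end{document}
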